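# Norm varieties at the prime 2 split only symbols

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic 0, a class in $H^n(k,\mathbb Z/2)$ that is split by a $\nu_{n-1}$-variety is a pure symbol. This proves the symbol conjecture for norm varieties at the prime 2. It implies Vishik's conjecture on binary motives, the maximal splitting conjecture for quadratic forms, and that Semenov's degree 5 invariant of $E_8$ is always a symbol. Along the way we prove a conjecture of Kahn, Rost and Sujatha on the unramified cohomology of quadrics.

## 1. Introduction

All fields have characteristic 0, and $H^n(F)=H^n(F,\mathbb Z/2)$. A *symbol* is a class $(a_1)\cup\dots\cup(a_n)$.

A *$\nu_i$-variety* is a smooth projective variety $Y$ of pure dimension $2^i-1$ whose Milnor number $s(Y)$ is $2$ modulo $4$. Here $s(Y)$ is the degree of the sum of the $(2^i-1)$-th powers of the Chern roots of $T_Y$; for $i=0$ it is the degree of $Y$. Smooth quadrics of dimension $2^i-1$ are examples.

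Every symbol of degree $n$ is split by a $\nu_{n-1}$-variety, namely its norm quadric. Semenov [Se] went in the opposite direction and constructed cohomology classes from varieties and motives. He recorded the conjecture that every class with a norm variety is a symbol [Se, §4]. We prove it at the prime 2.

**Theorem A.** *Let $u\in H^n(k)$, and let $X$ be an irreducible $\nu_{n-1}$-variety with $u_{k(X)}=0$. Then $u$ is a symbol over $k$.*

**Theorem B.** *Let $N\ge1$, and let $q$ be a quadratic form with $\dim q>2^N$. Then $H^N(k)\to H^N_{\rm nr}(k(q)/k)$ is bijective.*

**Corollary C.**

1. *Let $n\ge 2$, and let $q$ be anisotropic with $\dim q>2^{n-1}$. Then $H^n(k)\to H^n(k(q))$ has a nonzero kernel if and only if $q$ is a neighbour of an $n$-fold Pfister form.*
2. *Let $n\ge3$. An anisotropic form $q$ with maximal splitting and $2^{n-1}+2^{n-3}<\dim q\le 2^n$ is a Pfister neighbour.*
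3. *Let $M$ be an indecomposable summand of the mod 2 Chow motive of a quadric, or of a projective homogeneous variety of inner type. If $M$ is geometrically a sum of two Tate motives, then $M$ is a Tate twist of the Rost motive of a symbol.*
4. *Let $G$ be a group of type $E_8$ whose Rost invariant has trivial even component. Then Semenov's invariant $u(G)\in H^5(k)$ is a symbol. Thus there is a 5-fold Pfister form $\pi_G$ such that, for every $F/k$, the group $G$ splits over an odd degree extension of $F$ if and only if $(\pi_G)_F$ is hyperbolic.*

**Previous results.**

- Theorem B and C(1) were conjectured by Kahn, Rost and Sujatha and were known in degrees at most 4; see [KRS] and [LS, §7]. Injectivity in Theorem B is due to Orlov, Vishik and Voevodsky [OVV].
- Izhboldin and Vishik [IV] proved C(2) when $\dim q\ge 2^n-7$ and reduced the general case to C(1). The lower bound in C(2) is sharp [Ho].
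- For quadrics, C(3) is Vishik's conjecture [Vi1]. Izhboldin–Vishik [IV] and Semenov [Se] attached cohomology classes to binary motives, but did not show that these classes are symbols. The problem is still listed as a conjecture in [SZ, Conj. 9.8] and [GHZ, §3].
- Garibaldi and Semenov [GS] computed $u(G)$ for certain groups of type $E_8$. For the compact form over $\mathbb Q$, statement C(4) is Serre's question, which was answered in [Se].

Our proof uses quadratic forms. It does not treat odd primes.

**Method.** An unstable relation between motivic Steenrod operations gives Theorem B (§§2–3). We then lift $u$ to a Witt class $w$ that vanishes over $k(X)$ (§4). All nonzero anisotropic parts of $w$ have dimension an odd multiple of $2^n$ (§5). Finally we use Theorem B to correct $w$, one power of the fundamental ideal at a time, until it has dimension $2^n$ (§6).

Sections 2–3 build on Voevodsky's arguments in [V2, V4] and on the classes $r_i$ of [Vi3]. Section 5 adapts the method of [Vi2]. When $X$ is a quadric, the divisibility by $2^n$ proved there is due to Scully [Sc].

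**Facts on quadratic forms.** We use the Milnor conjectures [V2, OVV], in particular $e_m:I^m/I^{m+1}\cong H^m$. For $w\in W(F)$, $\dim w$ is the dimension of its anisotropic representative. By the Arason–Pfister Hauptsatz, a nonzero $w\in I^m$ has $\dim w\ge2^m$, with equality only if $w$ is similar to a Pfister form. We also use three published results.

- **(Q1)** If $\phi$ is anisotropic and $2^{M-1}<\dim\phi\le2^M$, then its first Witt index satisfies $i_1(\phi)\le\dim\phi-2^{M-1}$ [Ho]. Equality is called *maximal splitting*.
- **(Q2)** If such a form $\phi$ over $F$ has maximal splitting and $\dim\phi>2^{M-1}+2^{M-3}$, then $H^M(F)\to H^M(F(\phi))$ is not injective [IV].
- **(Q3)** Every nonzero class in $H^M(F)$ becomes a nonzero symbol over some extension of $F$ [OVV, Thm. 2.10].

## 2. An unstable relation

Write $H^{a,b}$ for mod 2 motivic cohomology and $\mathbf H$ for its spectrum. Then $H^{**}(k)=\Lambda[\tau]$, where $\Lambda=K^M_*(k)/2$ and $\tau\in H^{0,1}$. Put $\rho=(-1)\in H^{1,1}$ and $\mathfrak a=(\tau,\rho)$.

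The Milnor operation $Q_i$ has bidegree $(2^{i+1}-1,2^i-1)$. These operations commute, square to zero and are $\Lambda$-linear. They satisfy
$$Q_i(xy)=Q_i(x)y+xQ_i(y)+\sum\rho^{h}Q'(x)Q''(y),\tag{1}$$
where $Q'$ and $Q''$ are nonempty products of operations $Q_j$ with $j<i$ [V1, §13]. The operations and their Cartan formulas exist on the level of spectra [HKØ].

**Lemma 2.1.** *Let $N\ge1$ and $\ell=2^N-1$. Let $\mathcal Y$ be a smooth simplicial scheme, and let $x\in H^{a,b}(\mathcal Y)$ with $a\le2\ell+1$ and $0\le b\le\ell$. Suppose $Q_0x=\dots=Q_{N-1}x=0$. Then, modulo $\mathfrak aH^{**}(\mathcal Y)$,*
$$Q_Nx\equiv\begin{cases}\tau^{\ell-b}x^2&\text{if }a=2\ell+1,\\ 0&\text{if }a<2\ell+1.\end{cases}$$

*Proof.* Modulo $\mathfrak a$, the dual Steenrod algebra is exterior on the $\tau_i$ and polynomial on the $\xi_i$, with Milnor's coproduct [V1, §12]. Put $P^m=Sq^{2m}$. Dualizing gives Milnor's rule $Q_jP^m\equiv P^mQ_j+Q_{j+1}P^{m-2^j}$. Hence
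$$Sq^{2\ell+1}x=Q_0P^\ell x\equiv Q_1P^{\ell-1}x\equiv Q_2P^{\ell-3}x\equiv\dots\equiv Q_Nx .$$

It now suffices to prove
$$Sq^{2\ell+1}\iota\equiv\tau^{\ell-b}\iota^2\pmod\rho\tag{2}$$
for the universal class $\iota$ on the Eilenberg–MacLane space $\mathcal K=K(\mathbb Z/2(b),2\ell+1)$. Indeed, if $a<2\ell+1$, we apply (2) to a simplicial suspension of $x$, whose square is zero.

Since $2\ell+1\ge 2b$, the mod 2 motive of $\mathcal K$ is a direct sum of shifted Tate motives [V3, Cor. 3.28]. Thus $\tilde H^{**}(\mathcal K)/\rho$ is a product of shifts of $(\Lambda/\rho)[\tau]$. Multiplication by $\tau$ is therefore injective on it.

Put $z=\tau^{\ell-b}\iota\in\tilde H^{2\ell+1,\ell}$. Let $t\in H^{1,1}(B\mu_2)$ and $v=Sq^1t$ be the standard generators. Then $t^2=\tau v+\rho t$, and $Sq^jt=0$ for $j\ge 2$. On bidegree $(2\ell+2,\ell+1)$ the operation $Sq^{2\ell+2}$ is squaring [V1, §9]. The Cartan formula therefore gives
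$$z^2(\tau v+\rho t)=Sq^{2\ell+2}(zt)=Sq^{2\ell+2}(z)\,t+\tau Sq^{2\ell+1}(z)\,v .$$
Comparing coefficients of $v$ [V1, Thm. 6.10] yields $\tau Sq^{2\ell+1}z=\tau z^2$. Modulo $\rho$, the Steenrod squares commute with multiplication by $\tau$. Cancelling $\tau^{\ell-b+1}$ gives (2). ∎

## 3. The cohomology of the Čech object

Let $X$ be smooth and projective. Let $\mathcal X$ be its Čech simplicial scheme, and let $\tilde{\mathcal X}$ be the cone of $\mathcal X_+\to S^0$. Then $\tilde{\mathcal X}$ is an idempotent ring in $SH(k)$, and $\tilde{\mathcal X}\wedge Y_+=0$ for every smooth $Y$ mapping to $X$. If such a $Y$ is projective, then also $\tilde{\mathcal X}\wedge Y_+^\vee=0$, because $Y_+^\vee$ is a retract of $Y_+^\vee\wedge Y_+\wedge Y_+^\vee$.

Define
$$L^{a,b}=[\mathbb 1,\Sigma^{a,b}\tilde{\mathcal X}\wedge\mathbf H],\qquad
\hat H^{a,b}=[\mathbb 1,\Sigma^{a,b}\tilde{\mathcal X}\wedge \underline{\rm Hom}(\mathcal X_+,\mathbf H)],\qquad
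D^{a,b}=\tilde H^{a+1,b}(\tilde{\mathcal X}).$$
Steenrod operations act on all three. Both $L$ and $\hat H$ are commutative rings, and there are ring maps $L\to\hat H\leftarrow H^{**}(\mathcal X)$. A subscript $j$ denotes the part with $a-b=j$.

By the Beilinson–Lichtenbaum theorem, $D_j=0$ for $j\le0$ [Se, Lemma 3.13]. For $a>b$ we have $D^{a,b}=H^{a,b}(\mathcal X)$, which is zero if $b<0$.

The spectra $\mathcal X_+\wedge\mathbf H$ and $\tilde{\mathcal X}\wedge\mathbf H$ are connective for the homotopy $t$-structure. Hence $L_j=0$ for $j>0$, and $\Lambda\to L_0$ is onto. Moreover, $L^{0,0}$ is the cokernel of $\deg:CH_0(X)\to\mathbb Z/2$.

The fibre of $\mathbf H\to\underline{\rm Hom}(\mathcal X_+,\mathbf H)$ is an $\tilde{\mathcal X}$-module, so smashing with $\tilde{\mathcal X}$ does not change it. This gives a long exact sequence relating $L$, $\hat H$ and $D$. Its connecting maps $D_j\to L_{j+1}$ vanish by the ranges above. Consequently
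$$L=\hat H_{\le0},\qquad D=\hat H/L,\qquad \hat H=0\iff X\text{ has a zero-cycle of odd degree}.\tag{3}$$
In particular, $D$ is an $L$-module.

Let $\mathcal H^m$ be the sheaf of unramified cohomology, and let $\mathbf k$ be the homotopy module $(\mathcal H^m)_m$. The Beilinson–Lichtenbaum theorem gives a triangle
$$\Sigma^{0,-1}\mathbf H\xrightarrow{\tau}\mathbf H\xrightarrow{c}\mathbf k\xrightarrow{\partial}\Sigma^{1,-1}\mathbf H,\tag{4}$$
and hence exact sequences
$$0\to D^{m,m-1}\to H^m(k)\to H^0(\mathcal X,\mathcal H^m)\xrightarrow{\partial}D^{m+1,m-1}.\tag{5}$$
If $X$ is irreducible, this identifies $D^{m,m-1}$ with the kernel of $H^m(k)\to H^m(k(X))$.

Say that $X$ has *level $\ge N$* if, for each $0\le i\le N$, some $\nu_i$-variety maps to $X$. A quadric of dimension at least $2^N-1$ has level $\ge N$, as its subquadrics show. So does a $\nu_N$-variety with no zero-cycle of odd degree, by a result of Vishik [Se, Prop. 2.7].

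**Lemma 3.1.** *Suppose $X$ has level $\ge N$. For $0\le i\le N$ there is $r_i\in L^{1-2^{i+1},\,1-2^i}$ with $Q_ir_i=1$ and $Q_jr_i=0$ for $j<i$. Consequently, in $\hat H$ and in $D$,*
$$x=r_iQ_ix+Q_i(r_ix).\tag{6}$$
*In particular, $x=r_iQ_ix$ for $x\in D_j$ with $j\le2^i$.*

*Proof.* Take a $\nu_i$-variety $Y\to X$, and put $e=2^i-1$. Let $C$ be the cone of $\mathbb 1\to Y_+^\vee={\rm Th}(-T_Y)$. The Thom class vanishes on $\mathbb 1$: by weight if $e>0$, and because $\deg Y$ is even if $e=0$. So it extends to a class $\alpha\in H^{-2e,-e}(C)$.

For $j<i$, the class $Q_j\alpha$ lies in a zero group. Voevodsky shows that $Q_i\alpha$ is $s(Y)/2$ times the pullback of the generator along $C\to S^1$ ([V2, §3], [V4, Lemma 4.1]). For $i=0$ this is immediate from the definition of the Bockstein.

The map $C\to S^1$ becomes an equivalence after smashing with $\tilde{\mathcal X}$. Thus $\alpha$ defines the required class $r_i$. Formula (6) follows from (1). The last assertion holds because $r_ix\in D_{j-2^i}=0$. ∎

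**Theorem 3.2.** *If $X$ has level $\ge N\ge1$, then $D^{a,b}=0$ whenever $a\le N+1$ and $b\le N-1$.*

*Proof.* We may assume $a>b\ge0$, and we induct on $a+b$. Let $y\in D^{a,b}=H^{a,b}(\mathcal X)$. Put $y_0=y$ and $y_{i+1}=Q_iy_i$.

The class $r_iy_i$ lies in $D^{a-i-1,b-i}$, which is zero by induction. By (6), $y_i=r_iy_{i+1}$. Therefore $y=r_0\cdots r_N\,y_{N+1}$.

With $\ell=2^N-1$, the class $y_N$ has degree $a+2\ell-N\le2\ell+1$ and weight $b+\ell-N\le\ell-1$. It is killed by $Q_0,\dots,Q_{N-1}$. Lemma 2.1 gives $y_{N+1}\in\mathfrak aD$. Hence
$$y\in\tau D^{a,b-1}+\rho D^{a-1,b-1}=0.\qquad∎$$

*Proof of Theorem B.* Let $X$ be the quadric of $q$. The extension $k(X\times X)/k(X)$ is purely transcendental. So both projections induce isomorphisms $\mathcal H^N(X)\to\mathcal H^N(X\times X)$. Both are inverse to restriction to the diagonal, so they agree. Thus $H^0(\mathcal X,\mathcal H^N)=H^N_{\rm nr}(k(q)/k)$. Now apply (5) and Theorem 3.2. ∎

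**Proposition 3.3.** *Let $n\ge2$, and let $X$ be irreducible of level $\ge n-1$. Let $0\ne u\in H^n(k)$ vanish over $k(X)$, and let $\delta\in D^{n,n-1}$ correspond to $u$.*

*(a) We have $D_1=\Lambda\delta$ and $D_2=\Lambda Q_0\delta$. In particular, $u$ is the only nonzero class in $H^n(k)$ that vanishes over $k(X)$.*

*(b) For every $F/k$, $u_F=0$ if and only if $X_F$ has a zero-cycle of odd degree.*

*Proof.* Put $d=2^{n-1}-1$ and $\mu=Q_{n-2}\cdots Q_0\delta\in H^{2d+1,d}(\mathcal X)$. By Lemmas 3.1 and 2.1, in $D$ we have
$$\delta=r_0\cdots r_{n-1}Q_{n-1}\mu\equiv r_0\cdots r_{n-1}\mu^2\pmod{\mathfrak aD}.$$
The element $r_{n-1}\mu\in\hat H^{0,0}=L^{0,0}$ is $0$ or $1$. If it were $0$, then $\delta$ would lie in $\tau D^{n,n-2}+\rho D^{n-1,n-2}$. That group is zero by Theorem 3.2. So $r_{n-1}\mu=1$, and $\mu$ is a unit of $\hat H$.

It follows that $D_{d+1}=\hat H_0\,\mu=\Lambda\mu$. By Lemma 3.1, every map in
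$$D_1\xrightarrow{Q_0}D_2\xrightarrow{Q_1}\cdots\xrightarrow{Q_{n-2}}D_{d+1}$$
is injective. The composite maps $\Lambda\delta$ onto $D_{d+1}$. This proves (a).

If $u_F=0$, then the unit $\mu$ becomes zero over $F$, so $\hat H=0$ over $F$. Conversely, $\hat H=0$ over $F$ forces $\delta_F=0$. Thus (b) follows from (3). ∎

## 4. Lifting to the Witt ring

In §§4–6, $X$ and $u$ are as in Theorem A. We may assume $n\ge2$ and $u\neq0$. The data and the equality $u_{k(X)}=0$ descend to a finitely generated subfield. So we also assume that **$k$ is finitely generated over $\mathbb Q$**.

By specialization, $u$ vanishes at every point of $X$. Hence $X$ has no zero-cycle of odd degree, and it has level $\ge n-1$. Put
$$d=2^{n-1}-1,\qquad J=\ker\big(W(k)\to W(k(X))\big).$$

We need a standard fact about a finitely generated field $F$. Since $F(\sqrt{-1})$ has finite cohomological dimension, $I^m(F)$ is torsion free and equals $2I^{m-1}(F)$ for large $m$ [EKM, §35]. Signatures detect non-torsion classes. Also, a 2-power multiple of the indicator function of any basic clopen set of orderings is the signature of a Pfister form. Therefore:

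**(S)** *For all large $m$, the total signature is an isomorphism from $I^m(F)$ onto the group of continuous functions ${\rm Ord}(F)\to2^m\mathbb Z$.*

If $F$ has no orderings, this says that $I^m(F)=0$.

**Lemma 4.1.** *If $w\in W(k)$ and $w_{k(X)}\in I^m$, then $e_m(w_{k(X)})$ comes from $H^m(k)$.*

*Proof.* The unramified sheaves $\mathbf I^j$ form a homotopy module, and $\mathbf I^j/\mathbf I^{j+1}=\mathcal H^j$ [Mo]. The connecting maps, followed by reduction, give a Bockstein $\beta:\mathbf k\to\Sigma^{2,1}\mathbf k$. It kills every class that lifts to the cohomology of $\mathbf I^j$. On Chow groups modulo 2 it equals $Sq^2$ [To].

We first compare $\beta$ with $\partial$. The endomorphisms of $\mathbf H$ form the motivic Steenrod algebra [HKØ, Thm. 1.1]. This algebra is zero in bidegree $(3,0)$, so $\partial\beta c=0$. Hence $\beta$ extends to a morphism from the triangle (4) to its $(2,1)$-suspension. That is, there are operations $\theta_0,\theta$ of bidegree $(2,1)$ with
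$$\beta c=c\,\theta_0,\qquad \partial\beta=\theta\,\partial,\qquad \tau\theta=\theta_0\tau .$$

Every operation of bidegree $(2,1)$ has the form $\epsilon Sq^2+aSq^1$, with $\epsilon\in\mathbb Z/2$ and $a\in H^{1,1}(k)$. Evaluate on the hyperplane class $h$ of $\mathbb P^2$. Since $\beta h=h^2$, we have $\theta_0=Sq^2+a_0Sq^1$. Then $\tau\theta(h)=\theta_0(\tau h)=\tau h^2+a_0\rho h$. This forces $\theta=Sq^2+aSq^1$ for some $a$.

Now $w$ defines a section in $H^0(\mathcal X,\mathbf I^m)$. Its image $x\in H^0(\mathcal X,\mathcal H^m)$ satisfies $\beta x=0$, so $\theta\partial x=0$. By Proposition 3.3(a), $\partial x=Sq^1z$ for some $z\in D_1$, and $Sq^1$ vanishes on $D_2$. Since $Sq^2z\in D_2$, we get
$$Q_1z=Sq^2Sq^1z+Sq^1Sq^2z=\theta\partial x=0 .$$
By Lemma 3.1, $z=0$. Thus $\partial x=0$, and (5) finishes the proof. ∎

**Proposition 4.2.** *Every $\omega\in H^N(k)$ with $\omega_{k(X)}=0$ equals $e_N(t)$ for some $t\in I^N(k)\cap J$.*

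*Proof.* Choose any lift $t\in I^N(k)$. Then $t_{k(X)}\in I^{N+1}$. Choose $m>N$ such that (S) holds for $k$ and for $k(X)$. Applying Lemma 4.1 repeatedly, we change $t$ by elements of $I^{N+1}(k)$ until $t_{k(X)}\in I^m$.

The orderings of $k$ that extend to $k(X)$ are those over whose real closure $X$ has a point. They form a clopen set $U$, by Tarski's theorem. Consider the function equal to ${\rm sgn}\,t$ on $U$ and to $0$ elsewhere. It has values in $2^m\mathbb Z$, so it is the signature of some $t'\in I^m(k)$. Then $(t-t')_{k(X)}\in I^m$ has zero signature, so it is zero. ∎

## 5. The dimensions of a lift

Call $w\in W(k)$ *admissible* if $w\in I^n(k)\cap J$ and $e_n(w)=u$. Admissible classes exist by Proposition 4.2.

**Proposition 5.1.** *Let $w$ be admissible. For every $F/k$, $\dim w_F$ is zero or an odd multiple of $2^n$.*

*Proof.* On a projective variety with no zero-cycle of odd degree, half the degree is a homomorphism $\lambda:CH_0/2\to\mathbb Z/2$. It is compatible with push-forward.

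For a morphism $g:P\to Y$ of smooth projective varieties, the Steenrod operations $S^j$ on $CH/2$ satisfy the Wu formula [EKM, §61]:
$$S^j(g_*1)=g_*c_j(g^*T_Y-T_P).\tag{7}$$
Put $b_j=c_j(-T_X)$.

*Step 1: $\lambda(b_d)=1$.* The number $b(Y)=\deg c_{\dim Y}(-T_Y)$ is multiplicative, and it is even when $\dim Y>0$. In the Lazard ring, $[X]$ is a multiple of the class of a $d$-dimensional quadric plus a sum of products $vx$, where $v$ has even Chern numbers and $\dim x>0$ [Se, 2.6]. Both $s$ and $b$ are divisible by 4 on these products. Both are $2$ modulo $4$ on the quadric. So $b(X)\equiv s(X)\equiv2\pmod 4$.

*Step 2: a Lagrangian bundle.* Let $\phi$ be the anisotropic representative of $w$. It is hyperbolic over $k(X)$. So $X$ maps rationally to a component $\Gamma$ of the maximal orthogonal Grassmannian of $\phi$. For the rest of this proof, replace $X$ by a smooth blow-up on which this map is a morphism. By (7), Step 1 remains true.

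We obtain a Lagrangian subbundle $\mathcal E\subset\phi\otimes\mathcal O_X$. Put $\gamma_t=c_t(\mathcal E^\vee)=c_t(-\mathcal E)$ and $\epsilon=\lambda(\gamma_d)$.

Over $\bar k$, the $t$-th Chern class of the dual tautological bundle on $\Gamma$ is $2z_t$, where $z_t$ is a special Schubert class. Modulo 2, $z_t$ is defined over $k$ unless $2t+2$ is the dimension of a form in the generic splitting tower of $\phi$ [EKM, §86 and Prop. 88.8]. By the Hauptsatz, $z_t$ is therefore defined over $k$ modulo 2 for $0<t<d$. All zero-cycles on $X$ have even degree, so
$$\lambda(\gamma_t\alpha)=0\qquad\text{for }0<t<d,\ \alpha\in CH^{d-t}(X).\tag{8}$$

*Step 3: removing hyperbolic planes.* Suppose $w_F\neq0$. By Springer's theorem, $X_F$ has no zero-cycle of odd degree. We claim that the anisotropic representative of $w_F$ has a Lagrangian subbundle on $X_F$ with the same Chern classes as $\mathcal E$.

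Suppose an isotropic representative, of dimension $2m$, has such a subbundle, again written $\mathcal E$. Then $m\ge d+2$ by the Hauptsatz. The image of $\mathbb P(\mathcal E)$ in the quadric has dimension at most $d+m-1<2m-2$. Rational points are dense in an isotropic quadric, so there is an isotropic vector $v$ over $F$ lying in no fibre of $\mathcal E$.

Pairing with $v$ is then a surjection $\mathcal E\to\mathcal O$. Its kernel is a Lagrangian subbundle of $(v^\perp/v)\otimes\mathcal O$ with the same Chern classes as $\mathcal E$. Repeating this proves the claim.

*Step 4: the computation.* Let $\dim w_F=2m>0$, so that $m\ge d+1$. Let $Y$ be the corresponding anisotropic quadric, and let $\mathcal E$ be the bundle from Step 3. Consider $g:\mathbb P(\mathcal E)\to Y$, and let $h$ be the hyperplane class. The virtual normal bundle of $g$ is
$$\mathcal N=\mathcal E^\vee(1)-\mathcal O(2)-T_X .$$
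The class $g_*1$ has codimension $m-1-d$, so $S^j(g_*1)=0$ for $j>m-1-d$. By (7),
$$\lambda\big(h^{a-1}c_{m+d-a}(\mathcal N)\big)=0\qquad\text{for }1\le a\le d+1 .$$

Modulo 2 we have $c(\mathcal O(2))=1$ and $c_i(\mathcal E^\vee(1))=\sum_t\binom{m-t}{i-t}\gamma_th^{i-t}$. The push-forward of $h^{m-1+s}$ to $X_F$ is $\gamma_s$. Hence
$$\sum_{s,t\ge0,\ s+t\le d}\binom{m-t}{m-a+s}\lambda(\gamma_s\gamma_tb_{d-s-t})=0 .$$
By (8), only $(s,t)=(0,0),(d,0),(0,d)$ contribute. Using Step 1, we obtain
$$\binom ma+\epsilon\left[\binom m{a-d}+\binom{m-d}{a-d}\right]\equiv0\pmod 2 .$$
Since $d$ is odd, this says that $\binom ma$ is even for $1\le a\le d$ and that $\binom m{d+1}\equiv\epsilon$. By Lucas's theorem,
$$m\equiv\epsilon\,2^{n-1}\pmod{2^n}.$$

*Step 5: $\epsilon=1$.* Climb the generic splitting tower of $w$ until the dimension is at most $2^n$. By Theorem B, $u$ stays nonzero. So we reach a field $F$ with $\dim w_F=2^n$, and Step 4 gives $\epsilon=1$. Since $\epsilon$ does not depend on $F$, the proposition follows. ∎

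## 6. Proof of Theorem A

Call $E/k$ a *symbol field* if $u_E$ is a symbol, possibly zero. Let $\pi_E$ be the corresponding $n$-fold Pfister form. It is unique, so it is compatible with field extensions.

For $N\ge n+1$, call an admissible $w$ *$N$-good* if
$$w_E\equiv\pi_E\pmod{I^N(E)}\qquad\text{for every symbol field }E.$$
Every admissible class is $(n+1)$-good.

**Lemma 6.1.** *Let $w$ be $N$-good, and suppose $\dim w_F>2^n$. Then $\dim w_F\ge2^N-2^n$.*

*If equality holds, let $\phi$ be the anisotropic representative of $w_F$. Then there is a unique nonzero $v(\phi)\in H^N(F)$ that vanishes over $F(\phi)$. It vanishes over an extension $E/F$ exactly when $\phi_E$ is isotropic.*

*Proof.* Let $\psi$, defined over $F'$, be the last form of dimension greater than $2^n$ in the generic splitting tower of $w_F$. By Proposition 5.1, $\dim\psi$ is not a power of 2. So $\psi$ is not similar to a Pfister form, and it does not become hyperbolic over its own function field. The next form in the tower therefore has dimension $2^n$.

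Choose $M$ with $2^{M-1}<\dim\psi\le2^M$; then $M\ge n+2$. We have $i_1(\psi)=(\dim\psi-2^n)/2$, so (Q1) gives $\dim\psi\ge2^M-2^n$. Proposition 5.1 forces equality. Thus $\psi$ has maximal splitting, and $\dim\psi\ge\frac34 2^M$.

By (Q2), some nonzero $v\in H^M(F')$ vanishes over $F'(\psi)$. Apply Proposition 3.3 to the quadric of $\psi$. Together with Springer's theorem, it shows that $v$ is unique and that $v$ vanishes exactly over the fields where $\psi$ is isotropic.

By (Q3), $v$ becomes a nonzero symbol over some $E/F'$. Let $\sigma$ be its Pfister form. Then $\psi_E$ is anisotropic, and $\sigma$ is hyperbolic over $E(\psi)$. By the subform theorem, $\psi_E\perp\psi'$ is similar to $\sigma$ for some form $\psi'$ of dimension $2^n$. We have $\psi'\in I^n$ and $e_n(\psi')=u_E$. So $E$ is a symbol field.

The class $w_E-\pi_E\in I^N$ is nonzero and has dimension at most $2^M$. The Hauptsatz gives $M\ge N$. Therefore $\dim w_F\ge\dim\psi\ge2^N-2^n$. If equality holds, then $F'=F$, $\psi=\phi$ and $M=N$. ∎

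**Lemma 6.2.** *If $w$ is $N$-good, there is $\omega\in H^N(k)$ such that $\omega_E=e_N(w_E-\pi_E)$ for every symbol field $E$.*

*Proof.* We construct classes $\omega(F)\in H^N(F)$ for all $F/k$, compatible with all $k$-embeddings.

First suppose $\dim w_F\le2^N$. By Proposition 5.1 and Lemma 6.1, there are two cases.

1. $\dim w_F\le2^n$. Then $F$ is a symbol field. Put $\omega(F)=e_N(w_F-\pi_F)$.
2. $\dim w_F=2^N-2^n$ and $N\ge n+2$. Put $\omega(F)=v(\phi)$.

Compatibility within case 1 is clear. Within case 2 it follows from Lemma 6.1. Suppose $F\subset F'$, with $F$ in case 2 and $F'$ in case 1. Then $v(\phi)_{F'}=0$. Also $w_{F'}-\pi_{F'}\in I^N$ has dimension at most $2^{n+1}<2^N$, so it is zero. Thus compatibility holds here too.

Suppose a field $F$ in case 2 is a symbol field. Then $w_F-\pi_F$ is nonzero and has dimension at most $2^N$. So $e_N(w_F-\pi_F)$ is nonzero. It vanishes over $F(\phi)$ by the previous paragraph, and hence it equals $\omega(F)$.

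Now extend the family by induction on $\dim w_F$. Suppose $\dim w_F>2^N$, and let $Y$ be the corresponding anisotropic quadric. The class $\omega(F(Y))$ is already defined, and its two images in $H^N(F(Y\times Y))$ agree.

Let $Z\subset Y$ be a prime divisor. The valuation of $Z\times Y$ is trivial on the second copy of $F(Y)$. So the residue of $\omega(F(Y))$ at $Z$ vanishes over $F(Z\times Y)$. This field is purely transcendental over $F(Z)$, so the residue itself is zero. Hence $\omega(F(Y))$ is unramified. By Theorem B, it comes from a unique class $\omega(F)$.

For an embedding $F\to F'$, both $\omega(F)$ and $\omega(F')$ restrict to $\omega(F'(Y))$. By the injectivity in Theorem B, they are compatible. This completes the induction.

Put $\omega=\omega(k)$, and let $E$ be a symbol field. The required equality holds once we climb the splitting tower of $w_E$ until the dimension is at most $2^N$. By Theorem B, it already holds over $E$. ∎

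*Proof of Theorem A.* Suppose $w$ is $N$-good, and take $\omega$ from Lemma 6.2. The field $k(X)$ is a symbol field over which $w$ and $\pi$ both vanish. So $\omega_{k(X)}=0$. By Proposition 4.2, $\omega=e_N(t)$ with $t\in I^N(k)\cap J$. Then $w-t$ is $(N+1)$-good. Thus $N$-good classes exist for every $N$.

Choose $N>n$ such that (S) holds for $k$ and $k(X)$ in all degrees $m\ge N$. Let $w$ be $N$-good. Every real closure $k_P$ of $k$ is a symbol field. The function
$$P\mapsto{\rm sgn}(w_{k_P}-\pi_{k_P})$$
is continuous and has values in $2^N\mathbb Z$. It vanishes at the orderings that extend to $k(X)$. By (S), it is the signature of some $t\in I^N(k)\cap J$. Replacing $w$ by $w-t$, we may assume that $w_{k_P}=\pi_{k_P}$ for all $P$.

The class $\omega$ of Lemma 6.2 now vanishes over every real closure. By (S), $\omega=0$. So the same $w$ is $(N+1)$-good. Repeating this argument shows that $w$ is $N'$-good for every $N'\ge N$.

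Lemma 6.1 now forces $\dim w\le2^n$. Thus $w$ is similar to an $n$-fold Pfister form, and $u=e_n(w)$ is a symbol. ∎

## 7. Proof of Corollary C

**(1)** A nonzero class in the kernel also vanishes over the function field of a subquadric of dimension $2^{n-1}-1$. By Theorem A it is a symbol. Its Pfister form becomes hyperbolic over $k(q)$, so $q$ is a neighbour of that form by the subform theorem. The converse is clear.

**(2)** Combine (1) with (Q2).

**(3)** By [K1, Thm. 1.1], $M$ is a Tate twist of the upper motive $R$ of a projective homogeneous variety $Y$. For a quadric, $R$ may instead be the corestriction of such a motive from the discriminant extension $E$. In that case the motive over $E$ has rank one, so $R$ is the motive of ${\rm Spec}\,E$. This is the Rost motive of a symbol of degree 1.

Otherwise, $Y$ has no zero-cycle of odd degree, and geometrically $R=\mathbb F_2\oplus\mathbb F_2\{d\}$ for some $d>0$. Here $\{d\}=(d)[2d]$. Upper motives are self-dual: $R^\vee\{d\}\cong R$ [K2, §5]. Dualizing $R\to\mathbb F_2$ gives a map $y:\mathbb F_2\{d\}\to R$.

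Over any field where $Y$ has a point, both maps split, and $R=\mathbb F_2\oplus\mathbb F_2\{d\}$ by Rost nilpotence. Let $x$ generate $CH^d(R)/2$ over such a field. Then $\deg(xy)$ is odd. So some component of a cycle representing $y$ has a resolution $Z\to Y$ on which $x$ has odd degree.

The self-duality of $R$ is a cycle on $Y\times Y$ that becomes $x\times1+1\times x$ over such fields. Pull it back to $Z\times Z$. Over every field where $Z$ has a point, the pullback is a projector with image $\mathbb F_2\oplus\mathbb F_2\{d\}$. By Rost's lemma [Se, Lemma 6.2], $d=2^{n-1}-1$ for some $n\ge2$, and $Z$ is a $\nu_{n-1}$-variety. In particular, $Y$ has level $\ge n-1$.

Use the notation of §3 for $Y$. The maps $y$ and $R\to\mathbb F_2$ give a triangle of motives
$$\mathcal X\{d\}\to R\to\mathcal X\xrightarrow{\mu}\mathcal X\{d\}[1],$$
because exactness can be checked over the residue fields of $Y$, as in [V2, proof of Thm. 4.4]. Since $R^\vee\otimes\tilde{\mathcal X}=0$, the class $\mu$ is a unit in the ring $\hat H$. This ring is nonzero by (3).

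By Lemma 3.1 and formula (1), $Q_{n-2}\cdots Q_0(r_0\cdots r_{n-2})=1$. Hence $r_0\cdots r_{n-2}\mu\in\hat H^{n,n-1}=D^{n,n-1}$ is nonzero. It defines a nonzero class $u\in H^n(k)$ that vanishes at every point of $Y$, and so over $k(Z)$.

By Theorem A, $u$ is a symbol. By Proposition 3.3(b), $Y$ and the Pfister quadric of $u$ have zero-cycles of odd degree over the same fields. Their upper motives are therefore isomorphic [K1]. So $R$ is the Rost motive of $u$.

**(4)** If $u(G)\ne0$, the proof of [Se, Thm. 8.7] constructs an irreducible $\nu_4$-variety that splits $u(G)$. Theorem A shows that $u(G)$ is a symbol. The splitting criterion is then the statement of [Se, Thm. 8.7]. ∎
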